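# The gap-labelling conjecture is false in every dimension d ≥ 4

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bellissard's gap-labelling conjecture states that the gap labels of an aperiodic solid lie in the group $F$ generated by its pattern frequencies. It is known in dimensions $d\le 3$. We disprove it in every dimension $d\ge4$ and find the optimal replacement: the group of labels lies in $F/\lfloor d/2\rfloor!$, with equality for a suitable substitution tiling. In dimension four a nearest-neighbour magnetic Laplacian has a gap with a forbidden label. For lattice Schrödinger operators with real potential, the conjecture holds exactly when $d\le5$. For $d\ge4$ we also disprove the magnetic gap-labelling conjecture of Benameur and Mathai, for every constant field, and Matui's HK conjecture for free minimal $\mathbb Z^d$-actions.

## 1. Introduction

Belmonte, Lein and Măntoiu [BLM] introduced magnetic twisted crossed products over a general dynamical system as a setting for the spectral theory of equivariant families of magnetic Hamiltonians. A basic question about such a family is which values its integrated density of states can take in spectral gaps. We study it for Cantor systems, which model aperiodic solids.

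A *Cantor system* is a minimal action $T$ of $\mathbb Z^d$ on a Cantor set $X$, with an invariant probability measure $\mu$. Elements of $\mathcal A=C(X)\rtimes\mathbb Z^d$ are covariant families $(H_x)_{x\in X}$ of operators on $\ell^2(\mathbb Z^d)$, and $\tau(H)=\int\langle\delta_0,H_x\delta_0\rangle\,d\mu$ is a trace. The *label* of a spectral gap is the integrated density of states there, that is, the trace of the spectral projection below the gap. Put
$$F=\mu\big(C(X,\mathbb Z)\big),\qquad G=\tau\big(K_0(\mathcal A)\big).$$
Then $F\subset G$, and all labels lie in $G$. The **gap-labelling conjecture** [B] states that $G=F$.

For a real skew-symmetric matrix $\Theta$, let $\mathcal A_\Theta$ be the twisted crossed product, whose generating unitaries satisfy $u_ju_i=e^{2\pi\mathrm i\Theta_{ij}}u_iu_j$. Put $G_\Theta=\tau(K_0(\mathcal A_\Theta))$. The letter $I$ always denotes a subset of $\{1,\dots,d\}$ of even size. Define
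$$F_I=\mu\Big(\big(C(X,\mathbb Z)_{\mathbb Z^{I^c}}\big)^{\mathbb Z^I}\Big)\subset F,$$
where the subscript denotes coinvariants and the superscript invariants. Thus $F_\emptyset=F$. The **magnetic gap-labelling conjecture** [BM1, Conjecture 1] states that $G_\Theta\subset\sum_I\operatorname{Pf}(\Theta_I)F_I$.

### Previous results

The equality $G=F$ holds for $d\le3$; see [B] and Bellissard–Kellendonk–Legrand [BKL]. Three proofs for general $d$ were published [BBG, BO, KP]. They rely on an integrality property of the Chern character that was later recognised to be unproved [BM1, ADRS, LRT, M]. The best known results for $d\geq 4$ are the following.

- Akkermans, Don, Rosenberg and Schochet [ADRS, Remark 9.6] observed that $\lceil d/2\rceil!\,G\subset F$. Matui [M] proved $2G\subset F$ for free actions with $d=4,5$.
- Liu, Rosenberg and Treviño [LRT] disproved an equivariant variant of the conjecture, and found a four-dimensional tiling for which integrality of the Chern character fails. The discrepancy in that example is torsion, so it does not give $G\ne F$ [M, §1.2].
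- The magnetic conjecture, known for $d\le3$ [BM1], holds in all dimensions in special cases such as principal solenoidal tori [BM2].

A related problem is Matui's **HK conjecture**, which here reads $K_i(\mathcal A)\cong\bigoplus_jH_{i+2j}(\mathbb Z^d;C(X,\mathbb Z))$. For $\mathbb Z^d$-actions it goes back to Forrest and Hunton [FH]. It fails for some other groupoids [Sc, D]. For free $\mathbb Z^d$-actions, [M] proves it for $d\le3$ and leaves the general case open.

### New results

A *substitution system* will mean the subshift of a primitive substitution that replaces each letter by a cube of letters, on which $\mathbb Z^d$ acts freely. It is minimal and uniquely ergodic. Its suspension is the hull of an aperiodic, repetitive, self-similar tiling by coloured cubes.

**Theorem A.** *Let $k=\lfloor d/2\rfloor$. Every Cantor system satisfies $F\subset G\subset\frac1{k!}F$. For every $d\ge4$ there is a substitution system with*
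$$G=\tfrac1{k!}F,\qquad G/F\cong\mathbb Z/k!\,\mathbb Z .$$
*In particular, the gap-labelling conjecture holds in dimension $d$ if and only if $d\le3$.*

The extra labels occur in actual gaps of standard operators. Let $\Delta$ be the adjacency operator of $\mathbb Z^d$.

**Theorem B.** *(i) There is a substitution system $X\subset((\mathbb Z/4)^4)^{\mathbb Z^4}$ such that the magnetic Laplacians*
$$(H_a\phi)(n)=\sum_{j=1}^4\Big(\mathrm i^{\,a_j(n)}\phi(n+e_j)+\mathrm i^{-a_j(n-e_j)}\phi(n-e_j)\Big),\qquad a\in X,$$
*have a gap containing $(-5,-4)$ with label $1/16$, while every element of $F$ is a rational number with denominator not divisible by $16$.*

*(ii) If $d\le5$, then for every Cantor system and every $V\in C(X,\mathbb R)$, all gap labels of $-\Delta+V(T^nx)$ lie in $F$. For every $d\ge6$ this fails for some free uniquely ergodic Cantor system and some $V$ taking finitely many values.*

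**Theorem C.** *(i) For every $d\ge4$ and every $\Theta$, the magnetic gap-labelling conjecture fails for some substitution system.*

*(ii) Every Cantor system satisfies*
$$G_\Theta\subset\sum_I\frac1{n_I}\operatorname{Pf}(\Theta_I)F_I,\qquad n_I=\Big\lfloor\frac{d-|I|}2\Big\rfloor!\,.$$
*If the numbers $\operatorname{Pf}(\Theta_I)$ are linearly independent over $\mathbb Q$, then each $n_I$ is optimal: any positive integers $n'_I$ for which this inclusion holds for all Cantor systems satisfy $n_I\mid n'_I$.*

**Theorem D.** *For every $d\ge4$ there is a substitution system for which $K_*(\mathcal A)$ has an element of order $4$ and $H_*(\mathbb Z^d;C(X,\mathbb Z))$ has none. So the HK conjecture fails for a free minimal $\mathbb Z^d$-action.*

The upper bounds are short consequences of known index theorems. The main contribution is the construction of the examples.

### The idea

Consider all $\mathbb Z/q$-valued lattice vector potentials of a constant magnetic field with flux $1/q$ in each of $k$ coordinate planes. Over this space the magnetic cocycle is a coboundary. Hence the *untwisted* crossed product of any subsystem contains a projection of trace $q^{-k}$.

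Pattern frequencies, on the other hand, are cycles in a finite cell complex. When $k!\mid q$, this complex has an integral cycle of degree $q^k/k!$ (§2). After adding a large positive cycle to it, we realise it exactly, up to normalisation, as the frequency vector of a substitution (§§3–4). The denominators of the frequencies then miss a factor $k!$.

## 2. The complex of vector potentials

Fix $d\ge2$, $q\ge2$ and $0\le k\le d/2$. Put
$$\beta(n,n')=\sum_{j=1}^kn_{2j-1}n'_{2j}\pmod q .$$
Let $\Gamma=\mathbb Z/q\times\mathbb Z^d$, with product $(s,n)(s',n')=(s+s'+\beta(n,n'),\,n+n')$. This is a central extension of $\mathbb Z^d$. Its class is, up to sign, the reduction mod $q$ of
$$\omega=x_1x_2+\dots+x_{2k-1}x_{2k}\in H^2(\mathbb T^d;\mathbb Z),$$
where $x_1,\dots,x_d$ is the standard basis of $H^1(\mathbb T^d;\mathbb Z)$.

A *labelling* is a function $g$ from a subset of $\mathbb Z^d$ to $\mathbb Z/q$. We identify it with its graph $\{(g(n),n)\}\subset\Gamma$. Then $\Gamma$ acts on labellings by left multiplication:
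$$((s,v)g)(v+n)=s+g(n)+\beta(v,n).$$
A *pattern* is the $\Gamma$-orbit of a labelling of a box.

The *vector potential* $\nabla g$ assigns to the edge from $n$ to $n+e_i$ the value
$$\nabla_ig(n)=g(n+e_i)-g(n)-\beta(n,e_i).$$
One checks that $\nabla_i((s,v)g)(v+n)=\nabla_ig(n)$. On a box, $\nabla g$ determines $g$ up to a constant. So a pattern is the same as a vector potential on a box, up to ordinary translation.

Let $\mathcal X=\{\nabla g\mid g:\mathbb Z^d\to\mathbb Z/q\}$. It is a subshift on the alphabet $(\mathbb Z/q)^d$, with $(T^va)(n)=a(n+v)$. Every $a\in\mathcal X$ satisfies
$$a_i(n)+a_j(n+e_i)-a_j(n)-a_i(n+e_j)=\beta(e_j,e_i)-\beta(e_i,e_j).\tag{1}$$

Let $\tilde Y$ be the cube complex with one cell $(Q,g)$ for each unit lattice cube $Q\subset\mathbb R^d$, of any dimension, and each labelling $g$ of its vertices. Faces are obtained by restriction. The group $\Gamma$ acts freely, and $Y=\tilde Y/\Gamma$ is a finite complex of dimension $d$. It is a variant of the Anderson–Putnam complex [AP].

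The $d$-cells of $Y$ form the set $\mathcal P$ of patterns on $\{0,1\}^d$. Put
$$Z=H_d(Y;\mathbb Z)\subset\mathbb Z^{\mathcal P},\qquad \deg z=\sum_{p\in\mathcal P}z_p .$$
The projection $Y\to\mathbb T^d$ sends $z\in Z$ to $(\deg z)[\mathbb T^d]$.

If labellings $g,g'$ of $\mathbb Z^d$ differ at finitely many sites, then
$$[g',g]=\sum_{\dim Q=d}\big((Q,g'|_Q)-(Q,g|_Q)\big)$$
is a finite cycle in $\tilde Y$. If they differ at a single site $n$, we call the image of this cycle in $Z$ a *move*. A move depends only on $g'(n)-g(n)$ and the pattern of $g$ on $n+\{-1,0,1\}^d$. So the moves form a finite set, closed under negation. Let $Z_0\subset Z$ be the group they generate.

**Lemma 1.** *The classifying map $Y\to B\Gamma$ is an isomorphism on $H_j$ for $j<d$. On $H_d$ it is onto, with kernel $Z_0$. Moreover, $Z_0$ has finite index in $\ker(\deg:Z\to\mathbb Z)$.*

*Proof.* For a cube $Q$, a set $S$ of its vertices and a nowhere zero labelling $\varphi$ of $S$, put
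$$\langle Q,\varphi\rangle=\sum_{S'\subset S}(-1)^{|S\setminus S'|}(Q,\varphi1_{S'}),$$
where $\varphi1_{S'}$ is extended by zero. These chains form a basis of the chain complex of $\tilde Y$, because the change of basis is unitriangular. The restriction of $\langle Q,\varphi\rangle$ to a face $Q'$ is $\langle Q',\varphi\rangle$ if $S\subset Q'$, and is zero otherwise. So the chain complex is a direct sum, over pairs $(S,\varphi)$, of complexes spanned by the cubes containing $S$.

For $S=\emptyset$ the summand is the cellular complex of $\mathbb R^d$. Every other summand is a tensor product of $d$ complexes. The $i$-th factor is spanned by the vertices and edges of $\mathbb R$ that contain the $i$-th projection of $S$. It is either $\mathbb Z$ in degree one, or a surjection $\mathbb Z^2\to\mathbb Z$ from degree one to degree zero. So the homology of the summand is $\mathbb Z$, in degree $d$, generated by
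$$\sum_{Q\supset S,\ \dim Q=d}\langle Q,\varphi\rangle=\sum_{S'\subset S}(-1)^{|S\setminus S'|}[\varphi1_{S'},0].$$

Thus $\tilde Y$ is connected and $H_j(\tilde Y)=0$ for $0<j<d$. Changing one site at a time shows that the image of $H_d(\tilde Y)$ in $Z$ is $Z_0$. The spectral sequence $H_i(\Gamma;H_j(\tilde Y))\Rightarrow H_{i+j}(Y)$ now gives the isomorphisms for $j<d$ and an exact sequence
$$H_d(\tilde Y)\to Z\to H_d(\Gamma)\to0.$$
Finally, $\Gamma\to\mathbb Z^d$ is onto with finite kernel, so it is an isomorphism on rational homology. Hence $\ker(\deg)/Z_0$ is a finitely generated torsion group. ∎

**Lemma 2.** *If $k!\mid q$, there is $z\in Z$ with $\deg z=m:=q^k/k!$.*

*Proof.* The cohomology of $\mathcal B=\mathbb T^d\times\mathbb{CP}^\infty$ is $H^*(\mathbb T^d)\otimes\mathbb Z[c]$, with $c$ of degree two. Define a functional on $H^d(\mathcal B;\mathbb Z)$ by
$$\lambda(\alpha c^j)=m\,q^{-j}\,\langle\alpha\,\omega^j,[\mathbb T^d]\rangle,\qquad\alpha\in H^{d-2j}(\mathbb T^d;\mathbb Z).$$
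The class $\omega^j$ is divisible by $j!$, and vanishes for $j>k$. For $j\le k$, the number $m\,j!/q^j=q^{k-j}j!/k!$ is an integer. So $\lambda$ is integer-valued. The homology of $\mathcal B$ is free and of finite rank in each degree, so $\lambda$ is an element of $H_d(\mathcal B;\mathbb Z)$. Its image in $H_d(\mathbb T^d)$ is $m[\mathbb T^d]$.

By construction $\lambda$ vanishes on multiples of $qc-\omega$, so $\lambda\cap(qc-\omega)=0$. Let $\mathcal E\to\mathcal B$ be the circle bundle with Euler class $qc-\omega$. By the Gysin sequence, $\lambda$ lifts to $H_d(\mathcal E)$.

On $\mathcal E$ we have $\omega=qc$, so $\omega$ vanishes mod $q$. The space $B\Gamma$ is the homotopy fibre of the extension class $\mathbb T^d\to K(\mathbb Z/q,2)$. Hence $\mathcal E\to\mathbb T^d$ lifts to $B\Gamma$. This gives a class in $H_d(\Gamma)$ that maps to $m[\mathbb T^d]$. By Lemma 1 it comes from $Z$. ∎

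## 3. A substitution with prescribed frequencies

Let $L\ge3$ be odd with $L\equiv1\pmod q$. Let $h$ be a labelling of $D=\{r\in\mathbb Z^d:\|r\|_\infty\le(L-1)/2\}$. The sets $Ln+D$, called *blocks*, partition $\mathbb Z^d$. For a labelling $g$ define
$$(\sigma g)(Ln+r)=g(n)+h(r)+\beta(n,r),\qquad r\in D.\tag{2}$$
The map $\psi(s,n)=(s,Ln)$ is an endomorphism of $\Gamma$, and $\sigma$ replaces each point $\gamma$ of the graph of $g$ by $\psi(\gamma)h$. Therefore $\sigma(\gamma g)=\psi(\gamma)\sigma(g)$. So $\sigma$ acts on patterns and on $\mathcal X$, and $\sigma T^v=T^{Lv}\sigma$.

Formula (2) gives the following description of $\sigma a$ for $a\in\mathcal X$.

- On edges inside a block, $\sigma a$ is the translate of $\nabla h$, whatever $a$ is.
- On an edge from $Ln+D$ to $L(n+e_i)+D$, its value is $a_i(n)$ plus a constant that depends only on the position of the edge relative to $Ln$.

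Thus $\sigma$ is an ordinary cubical substitution on the alphabet $(\mathbb Z/q)^d$, and it is injective.

The substitution also defines a $\psi$-equivariant map of $\tilde Y$: dilate the cell $(Q,g)$ to $LQ$, subdivide it, and label it by $\sigma g$. This induces a cellular map $\sigma:Y\to Y$. Let $M$ be its matrix on $\mathbb Z^{\mathcal P}$. For $p\in\mathcal P$, the vector $Mp$ counts the patterns of $\sigma p$ on the unit cubes of $[0,L]^d$. The matrix $M$ preserves $Z$ and multiplies $\deg$ by $L^d$.

Let $\kappa(h)\in\mathbb Z^{\mathcal P}$ count the patterns of $h$ on the $(L-1)^d$ unit cubes with vertices in $D$. Each such cube has exactly one translate by $L\mathbb Z^d$ in $[0,L]^d$. Hence
$$Mw=(\deg w)\,\kappa(h)+Bw\qquad(w\in\mathbb Z^{\mathcal P}),\tag{3}$$
where $B$ counts the cubes that meet more than one block. The entries of $B$ are at most $dL^{d-1}$. They depend on $h$ only through its values on the outer layer of $D$.

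A vector is *positive* if all its entries are strictly positive.

**Proposition 3.** *For every $z\in Z$ there are $L$, $h$ and a positive $w\in Z$ such that*
$$\kappa(h)\text{ is positive},\qquad Mw=L^dw,\qquad\deg w\equiv\deg z\pmod{q^d}.$$

*Proof.* Choose a large multiple $P$ of $q$ and a $P\mathbb Z^d$-periodic labelling $y$ that shows every pattern on $\{-1,0,1\}^d$ somewhere inside $[0,P]^d$. Since $q\mid P$, the element $(0,v)\in\Gamma$ acts by ordinary translation when $v\in P\mathbb Z^d$. So $y$ defines a map $\mathbb R^d/P\mathbb Z^d\to Y$. The image $\bar y\in Z$ of the fundamental class counts the patterns of $y$ in one period. It is positive and has degree $P^d$.

For a large integer $N$ put
$$w=z+N\bar y,\qquad W=\deg w=\deg z+NP^d.$$
Then $w$ is positive. Let $\iota$ be the index of $Z_0$ in $\ker(\deg)$, and let $t$ be a large multiple of $\iota W$. Put $L=2tP+1$, so that $D=[-tP,tP]^d\cap\mathbb Z^d$. We start from $h_0=y|_D$, with matrix $M_0$, and then correct it. Note that $\kappa(h_0)=(2t)^d\bar y$.

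*Step 1: $M_0$ is congruent to the identity mod $t$.* In each coordinate, $[0,L]$ consists of a run of $tP$ unit intervals in one block, the middle interval $[tP,tP+1]$, and a run of $tP$ unit intervals in the next block. By (2), moving a unit cube by $P$ along a run does not change the pattern of $\sigma p$ on it. So the cubes other than $[tP,tP+1]^d$ fall into groups of $t$ with equal patterns.

At each vertex $Ln+r$ of the remaining cube we have $r\in P\mathbb Z^d$. If $g$ represents $p$, the label there is $g(n)+y(0)$. So this cube shows the pattern $p$, which proves the claim.

*Step 2: the error is a short sum of moves.* Put
$$u=\frac{L^dw-M_0w}{W}.$$
The numerator is a cycle of degree zero. It is divisible by $t$, by Step 1 and because $L\equiv1\pmod t$. Hence $u\in\iota\ker(\deg)\subset Z_0$. By (3), for fixed $N$,
$$\lim_{t\to\infty}\frac u{(2t)^d}=\frac{P^dw}W-\bar y=\frac{P^dz-(\deg z)\bar y}{W}.$$
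The right side tends to zero as $N\to\infty$.

The moves form a finite symmetric generating set of the lattice $Z_0$. So there is a constant $C$, independent of $N$ and $t$, such that every $u'\in Z_0$ is a sum of at most $C\|u'\|$ moves. Choose $N$ large and then $t$ large. Then $u$ is a sum of fewer than $(2t)^d$ moves.

*Step 3: correction.* The box $D$ consists of $(2t)^d$ period cells $Pv+[0,P]^d$. By the choice of $y$, any move can be performed in any period cell, by changing $h_0$ at one interior site. This affects only the unit cubes of that cell.

Perform the moves of Step 2 in distinct cells, and call the result $h$. Then $\kappa(h)=\kappa(h_0)+u$. At least one cell is untouched, so $\kappa(h)$ is positive. The outer layer of $D$ is untouched, so $B$ is unchanged. By (3), $Mw=M_0w+Wu=L^dw$. ∎

## 4. The subshift

Take $L,h,w$ as in Proposition 3, and put $W=\deg w$. The sets
$$X_n=\bigcup_{v\in\mathbb Z^d}T^v\sigma^n(\mathcal X)$$
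form a decreasing sequence of nonempty subshifts. Let $X=\bigcap_nX_n$.

**Proposition 4.** *$X$ is a substitution system, and $F\subset\frac1W\mathbb Z[1/L]$.*

*Proof.* The power $\sigma^n$ has the form (2), with $L^n$ in place of $L$ and a labelling $h_n$ in place of $h$. Moreover $h_{n+1}=\sigma^n(h)$.

*Minimality.* Every finite piece of a point of $X$ lies in $\sigma^np$ for some $n$ and some $p\in\mathcal P$. Since $\kappa(h)$ is positive, $p$ occurs in $h$. So $\sigma^np$ occurs in $h_{n+1}$, and hence in every point of $X$ with bounded gaps. Thus $X$ is minimal. Every letter occurs in the interior of $\nabla h$, so $\sigma$ is primitive, and $X$ is its subshift.

*Freeness.* Take two labellings of $\{0,1\}^d$ whose difference is the indicator of $(1,\dots,1)$. Their images under $\sigma^n$ both occur in $X$, and differ by the indicator of one block. Centre them at the corner where the $2^d$ blocks meet, and pass to a subsequence. This gives $a,a'\in X$ such that $a'-a$ is the ordinary discrete gradient of the indicator $1_O$ of an orthant $O$.

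If $T^v$ fixes one point of $X$, it fixes all points, by minimality. Then $1_{O+v}-1_O$ is constant mod $q$. It vanishes somewhere, so $O+v=O$ and $v=0$. In particular $X$ is infinite, and hence is a Cantor set.

*Frequencies.* Let $f\in C(X,\mathbb Z)$, and extend it to an element of $C(\mathcal X,\mathbb Z)$. For large $n$, the integer
$$f_n(p)=\sum_{v\in[0,L^n)^d\cap\mathbb Z^d}f(T^v\sigma^na)$$
depends only on the pattern $p$ of $a\in\mathcal X$ on $\{0,1\}^d$. This is because $\sigma^np$ covers the $(L^n-1)/2$-neighbourhood of $[0,L^n]^d$.

Extend $f_n$ linearly to $\mathbb Z^{\mathcal P}$. Then $f_{n+1}=f_n\circ M$. Since $Mw=L^dw$, the number
$$\bar f=\frac{f_n(w)}{W L^{nd}}\in\frac1W\mathbb Z[1/L]$$
is independent of large $n$.

Any two elements of $\sigma^n(\mathcal X)$ agree on the edges inside the blocks of $\sigma^n$. So $f_n(p)-f_n(p')=O(L^{n(d-1)})$, and therefore $L^{-nd}f_n(p)\to\bar f$ for every $p$. For each $n$, every point of $X$ is a translate of an element of $\sigma^n(\mathcal X)$. It follows that the averages of $f$ over large cubes converge to $\bar f$ uniformly on $X$. Thus $X$ is uniquely ergodic and $\mu(f)=\bar f$. ∎

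Let $R_q$ be the ring of rational numbers with denominator prime to $q$.

**Corollary 5.** *Let $1\le k\le d/2$ and $k!\mid q$. There is a substitution system $X\subset\mathcal X$ of the above form with*
$$F\subset\frac{k!}{q^k}R_q.\tag{4}$$
*In particular, for an integer $j$, the relation $jq^{-k}\in F$ implies $k!\mid j$.*

*Proof.* Apply Propositions 3 and 4 to the cycle of Lemma 2. Then $W\equiv m\pmod{q^d}$. Since $d>k$, the number $mq$ divides $q^d$. So $W=mW'$ with $W'\equiv1\pmod q$. Also $L\equiv1\pmod q$, and (4) follows. If $jq^{-k}\in F$, then $j/k!\in R_q$. Every prime factor of $k!$ divides $q$, so $k!\mid j$. ∎

## 5. Gap labels

### 5.1 Upper bounds

For a Cantor system, let $\Omega=(X\times\mathbb R^d)/\mathbb Z^d$ be the suspension. Its Čech cohomology is $H^*(\mathbb Z^d;C(X,\mathbb Z))$. In degree $d$ this is the group of coinvariants, on which $\mu$ is defined. Write $\mathrm{ch}_i$ for the part of the Chern character in cohomological degree $i$.

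We use the measured index theorem. It gives an isomorphism $K^d(\Omega)\cong K_0(\mathcal A_\Theta)$ under which
$$\tau(\xi)=\sum_I\pm\operatorname{Pf}(\Theta_I)\,\mu\big(x_I\cup\mathrm{ch}_{d-|I|}\xi\big),\qquad x_I=\prod_{i\in I}x_i.\tag{5}$$
For $\Theta=0$ the isomorphism is that of Connes–Thom [C], and (5) is the part of [BO, KP] that does not involve integrality; see also [ADRS]. For general $\Theta$ see [BM1, §3]. That paper treats even $d$. The odd case follows by adding a trivially acting generator and a zero row and column to $\Theta$.

The class $\lfloor i/2\rfloor!\,\mathrm{ch}_i$ always comes from integral cohomology. For $i=2j$ it is a Newton polynomial in the Chern classes. For $i=2j+1$, pass to the reduced suspension of $\Omega$. There cup products vanish, so $\mathrm{ch}_{2j+2}=\pm c_{j+1}/j!$.

An integral class of degree $d-|I|$ is represented by a Koszul cocycle $(f_J)_{|J|=d-|I|}$ with $f_J\in C(X,\mathbb Z)$. Its product with $x_I$ is represented by $\pm f_{I^c}$. For $i\in I$, the cocycle identity indexed by $I^c\cup\{i\}$ says that $f_{I^c}$ is $T^{e_i}$-invariant in the $\mathbb Z^{I^c}$-coinvariants. So $\mu(f_{I^c})\in F_I$, as noted in [BM2].

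Now (5) gives the inclusion in Theorem C(ii). The case $\Theta=0$ is the upper bound in Theorem A.

### 5.2 Proof of Theorem A

Let $k=\lfloor d/2\rfloor\ge2$ and $q=k!$, and take $X$ from Corollary 5. With $\zeta=e^{2\pi\mathrm i/q}$, the formula
$$(U_i\phi)(n)=\zeta^{a_i(n)}\phi(n+e_i),\qquad a\in X,$$
defines unitaries $U_i\in\mathcal A$. By (1),
$$U_{2j}U_{2j-1}=\zeta\,U_{2j-1}U_{2j}\qquad(1\le j\le k),$$
and all other pairs commute. Also $\tau(U_1^{n_1}\cdots U_d^{n_d})=0$ for $n\ne0$.

So there is a trace-preserving homomorphism $A_{1/q}^{\otimes k}\to\mathcal A$, where $A_{1/q}$ is the rotation algebra with its canonical trace. The Powers–Rieffel projection [R] in $A_{1/q}$ has trace $1/q$. Its $k$-th tensor power shows that $q^{-k}\in G$.

By Corollary 5, the order of $q^{-k}$ in $G/F$ is a multiple of $k!$. Since $F\subset\mathbb Q$, the group $\frac1{k!}F/F$ is cyclic of order dividing $k!$. By §5.1 it contains $G/F$. So the two groups coincide and have order $k!$. ∎

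The conclusion $q^{-k}\in G\setminus F$ does not use the index theorem.

### 5.3 Proof of Theorem B(i)

Take $d=4$, $k=2$ and $q=4$ in Corollary 5. Then $F\subset\frac18R_4$. With $U_j$ defined as above, $H=\sum_{j=1}^4(U_j+U_j^*)$.

The irreducible representations of $A_{1/4}$ are four-dimensional. In them, one generator is $e^{\mathrm is}$ times a cyclic shift, and the other is $e^{\mathrm it}\operatorname{diag}(1,\mathrm i,-1,-\mathrm i)$. The characteristic polynomial of $U_1+U_1^*+U_2+U_2^*$ is
$$E^4-8E^2+4-2\cos4s-2\cos4t.$$
Its roots are $\pm\sqrt{4\pm\rho}$ with $\rho\in[\sqrt8,4]$. So the lowest eigenvalue lies in $[-2.83,-2.61]$, and the other three exceed $-1.09$.

In each irreducible representation of $A_{1/4}\otimes A_{1/4}$, the operator $H$ therefore has one eigenvalue at most $-5.22$ and fifteen eigenvalues at least $-3.92$. The canonical trace is the average of the normalised traces of these representations. So $(-5,-4)$ lies in a gap with label $1/16$. ∎

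### 5.4 Proof of Theorem C

Let $X$ be as in Corollary 5, and regard $\omega$ as a skew-symmetric integer matrix. In $\mathcal A_\Theta$, the unitaries $U_i=\zeta^{a_i(0)}u_i$ satisfy the relations of the noncommutative torus with matrix $\Theta+\omega/q$, and $\tau$ induces its canonical trace. By Elliott's theorem ([E]; see also [BM1]), the range of this trace on $K_0$ is generated by the Pfaffians of the principal submatrices. Hence
$$\operatorname{Pf}\big((\Theta+\omega/q)_I\big)\in G_\Theta\quad\text{for all }I.\tag{6}$$

**Optimality in (ii).** Fix $I$ and put $k=\lfloor(d-|I|)/2\rfloor$. We may assume $k\ge2$. Number the coordinates so that $I_0=\{1,\dots,2k\}$ is disjoint from $I$, and take $q=k!$.

Expand the number (6) for the set $I\cup I_0$ as a rational combination of the independent numbers $\operatorname{Pf}(\Theta_{I'})$. The coefficient of $\operatorname{Pf}(\Theta_I)$ is $\pm q^{-k}$. All the groups $F_{I'}$ lie in $\mathbb Q$. So an inclusion with denominators $n'_{I'}$ forces $n'_Iq^{-k}\in F_I\subset F$. By Corollary 5, $k!\mid n'_I$.

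For (i) we need a bound on the groups $F_I$.

**Lemma 6.** *If $I$ contains an index $i\le2k$, then $F_I\subset q^{1-k}R_q$.*

*Proof.* Put $J=I^c$. An element of $F_I$ is $\mu(f)$, where
$$f\circ T^{e_l}-f=\sum_{j\in J}(f_{lj}\circ T^{e_j}-f_{lj})\qquad(l\in I)$$
for some $f,f_{lj}\in C(X,\mathbb Z)$. Extend these functions to elements of $C(\mathcal X,\mathbb Z)$. The identities hold on a neighbourhood of $X$, so by compactness they hold on some $X_n$.

For $a\in X_n$, let $A_r(a)$ be the average of $f(T^va)$ over $v\in\{0,\dots,r-1\}^J$. The identities give
$$\lim_{r\to\infty}\big(A_r(T^va)-A_r(a)\big)=0\qquad(v\in\mathbb Z^d).\tag{7}$$

If $i$ is odd, let $g_0=0$. Then $\nabla g_0(v)$ depends only on $v_1,v_3,\dots,v_{2k-1}$ mod $q$. If $i$ is even, let $g_0(v)=\beta(v,v)$. Then $\nabla g_0(v)$ depends only on $v_2,v_4,\dots,v_{2k}$ mod $q$. In both cases at most $k-1$ of these coordinates belong to $J$. So $\sigma^n\nabla g_0$ is fixed by a subgroup of $\mathbb Z^J$ of index dividing $q^{k-1}L^{n|J|}$. Hence $A_r(\sigma^n\nabla g_0)$ converges to some $\alpha\in q^{1-k}R_q$.

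Given any labelling $g$ of $\mathbb Z^d$, let $g'$ equal $g$ where $v_i\le0$ and $g_0$ where $v_i>0$. For large positive $t$, the numbers $A_r(T^{te_i}\sigma^n\nabla g')$ agree for all $r$ with those for $g_0$. For large negative $t$ they agree with those for $g$. By (7), $A_r\to\alpha$ at every point of $X_n$. Integrating gives $\mu(f)=\alpha$. ∎

**Proof of (i).** The group $\Lambda=\sum_I\mathbb Z\operatorname{Pf}(\Theta_I)$ is finitely generated and contains $1$. So $\Lambda\cap\mathbb Q=\frac1b\mathbb Z$ for some positive integer $b$. Take $k=\lfloor d/2\rfloor$ and $q=k!\,b$.

By (6) with $I=\{1,\dots,2k\}$, the group $G_\Theta$ contains an element of $q^{-k}+q^{1-k}\Lambda$. Every nonempty $I$ contains an index at most $2k$. So (4) and Lemma 6 give
$$\sum_I\operatorname{Pf}(\Theta_I)F_I\subset k!\,q^{-k}R_q+q^{1-k}R_q\Lambda.$$
If the conjecture held for $X$, we would have $1\in k!R_q+qR_q\Lambda$. Since $R_q\Lambda\cap\mathbb Q=\frac1bR_q$, this gives $1\in k!R_q$. That is impossible, because $k!\ge2$ divides $q$. ∎

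## 6. Real potentials: proof of Theorem B(ii)

### 6.1 Dimensions at most five

By Theorem A we may assume $d\in\{4,5\}$. A gap projection of $-\Delta+V$ lies in the real crossed product $C(X,\mathbb R)\rtimes\mathbb Z^d$. The Connes–Thom isomorphism holds for real $C^*$-algebras $\mathcal C$, in the form $KO_n(\mathcal C\rtimes\mathbb R^d)\cong KO_{n-d}(\mathcal C)$, and is compatible with complexification [K, S]. So by Morita equivalence and (5), the label is $\pm\mu(\mathrm{ch}_d\,\xi_{\mathbb C})$ for some $\xi\in KO^d(\Omega)$.

It suffices to show that $\mathrm{ch}_d\,\xi_{\mathbb C}$ is integral. Since $\Omega$ is an inverse limit of finite complexes of dimension at most $d$, we may work on one such complex.

We have $KO^j(\mathrm{pt})=0$ for $j=1,2,3,5$, and $KO^j(\mathrm{pt})=\mathbb Z$ for $j=0,4$. So in the Atiyah–Hirzebruch spectral sequence only $H^{d-4}(\,\cdot\,;\mathbb Z)$ and $H^d(\,\cdot\,;\mathbb Z)$ contribute to $KO^d$. Every class in $H^{d-4}$ is pulled back from a finite set if $d=4$, and from a circle if $d=5$.

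Subtracting from $\xi$ a class pulled back from that space, we may assume that $\xi$ vanishes on the $(d-1)$-skeleton. This does not change $\mathrm{ch}_d\,\xi_{\mathbb C}$. Now $\xi$ is pulled back from a wedge of $d$-spheres, where the Chern character is integral. ∎

### 6.2 Dimensions at least six

For an invertible self-adjoint matrix $H$ over $\mathcal A$, let $\nu(H)$ be the value of $\mathrm{Tr}\otimes\tau$ on its negative spectral projection. The function $\nu$ is locally constant and additive under direct sums. By polar decomposition, it is invariant under $H\mapsto S^*HS$ for invertible $S$.

Take $k=\lfloor d/2\rfloor\ge3$, and let $X$ and $q$ be as in §5.2. Then $2q^{-k}\notin F$. Let $\Pi\in\mathcal A$ be a projection of trace $q^{-k}$. Approximate $1-2\Pi$ closely by a self-adjoint polynomial $H'$ in the $U_i^{\pm1}$. Taking real and imaginary parts of matrix entries, put
$$H=\begin{pmatrix}\operatorname{Re}H'&-\operatorname{Im}H'\\ \operatorname{Im}H'&\operatorname{Re}H'\end{pmatrix}.$$
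This is unitarily equivalent to $H'\oplus\overline{H'}$, so $\nu(H)=2q^{-k}$.

The operators $H_a$ are real symmetric, and their entries are locally constant in $a$. Their off-diagonal entries are supported on the edges of a fixed periodic, locally finite graph $\mathcal G$ with vertex set $\mathbb Z^d\times\{1,2\}$. After adding a small generic multiple of the adjacency operator of $\mathcal G$, we may assume $H_a(u,v)\ne0$ for every edge $uv$ and every $a$. We now simulate $H$ by a potential, using a Schur complement.

**Wiring.** For large $N$ there are finite connected sets $S_u\subset\mathbb Z^d$ and sites $z_e$, indexed by the vertices and edges of $\mathcal G$, with the following properties.

- They are pairwise disjoint, and translation by $v$ in $\mathcal G$ corresponds to translation by $Nv$ in $\mathbb Z^d$.
- Distinct sets $S_u$ are not adjacent.
- For $e=uv$, the site $z_e$ has exactly two neighbours in $\bigcup_wS_w$, one in $S_u$ and one in $S_v$.

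Indeed, since $d\ge3$, general position gives a periodic piecewise linear embedding of $\mathcal G$ in $\mathbb R^d$ in which every edge contains a segment parallel to $e_1$. Dilate it by $N$. Replace the vertices and edges by lattice sites and paths at bounded distance, keeping the paths straight along these segments. Let $z_e$ be a middle site of the segment of $e$. Cutting the paths at the sites $z_e$ leaves the sets $S_u$.

**The potential.** For an edge $e=uv$ and a vertex $u$, put
$$t_e=-\frac1{H_a(u,v)},\qquad b_u=H_a(u,u)-\sum_{v\sim u}H_a(u,v).$$
For $n\in S_u$, let $d_u(n)$ be the number of neighbours of $n$ in $S_u$. For $\varepsilon>0$ define
$$V_a(n)=\begin{cases}d_u(n)+\varepsilon^2b_u/|S_u|,&n\in S_u,\\ \varepsilon^{-2}t_e,&n=z_e,\\ \varepsilon^{-4},&\text{otherwise.}\end{cases}$$
Then $V_a(n+Nv)=V_{T^va}(n)$. So $V$ is a locally constant function on the induced system $X'=X\times\{0,\dots,N-1\}^d$, in which $Nv$ acts as $T^v$ on the first factor. This system is free, minimal and uniquely ergodic. Its frequency group is $N^{-d}F$, and its crossed product is $M_{N^d}(\mathcal A)$ with the normalised trace.

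Write $\phi\in\ell^2(\mathbb Z^d)$ uniquely as
$$\phi=\varepsilon^{-1}\sum_u\xi_u1_{S_u}+\varepsilon\sum_e\eta_e\delta_{z_e}+\phi'+\varepsilon^2\phi''.$$
Here $\phi'$ is supported on $\bigcup S_u$ and has mean zero on each $S_u$, while $\phi''$ is supported off all the $S_u$ and $z_e$. This change of variables is periodic, so it is an invertible matrix over $\mathcal A$.

In the new variables, as $\varepsilon\to0$, the quadratic form of $-\Delta+V_a$ converges in norm, uniformly in $a$, to
$$\sum_ub_u|\xi_u|^2+\sum_{e=uv}\Big(t_e|\eta_e|^2-2\operatorname{Re}\,\bar\eta_e(\xi_u+\xi_v)\Big)+\langle\phi',\mathcal L\phi'\rangle+\|\phi''\|^2.$$
Here $\mathcal L$ is the direct sum of the graph Laplacians of the $S_u$. It annihilates the functions $1_{S_u}$ and is bounded below by a positive constant on the space of the $\phi'$. The substitution $\eta'_e=\eta_e-(\xi_u+\xi_v)/t_e$ turns the first two sums into
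$$\langle\xi,H_a\xi\rangle+\sum_et_e|\eta'_e|^2.$$

So for small $\varepsilon$ the operator $-\Delta+V$ is invertible, and the label of its gap at $0$ is
$$N^{-d}\Big(2q^{-k}+\sum_{e\bmod\mathbb Z^d}\mu\{a:t_e<0\}\Big).$$
The sum over $e$ lies in $F$, and $2q^{-k}$ does not. So the label is not in $N^{-d}F$. ∎

## 7. The HK conjecture: proof of Theorem D

We first identify the suspension $\Omega$ of a system from §4, following the method of [AP].

**Lemma 7.** *$\Omega$ is homeomorphic to $\varprojlim(Y,\sigma)$.*

*Proof.* We have $\sigma X\subset X$. By minimality, the sets $T^v\sigma X$ with $v\in D$ cover $X$. Each is minimal under $L\mathbb Z^d$, so any two are equal or disjoint.

The edges on which the elements of $\sigma X$ do not all agree are exactly those joining different blocks. This set of edges is invariant only under $L\mathbb Z^d$. So the sets $T^v\sigma X$, $v\in D$, are pairwise disjoint. Since $\sigma$ is injective, the map $\hat\sigma[a,x]=[\sigma a,Lx]$ is a homeomorphism of $\Omega$.

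Define $\pi:\Omega\to Y$ by sending $[\nabla g,x]$ to the point $x$ of the cell $(Q,g|_Q)$, where $Q\ni x$. This map is continuous and onto, and $\pi\hat\sigma=\sigma\pi$. By compactness, $\xi\mapsto(\pi\hat\sigma^{-n}\xi)_{n\ge0}$ maps $\Omega$ onto the inverse limit. It is injective, because $\pi\hat\sigma^{-n}\xi$ determines the configuration $\xi$ within distance $(L^n-3)/2$ of its marked point. ∎

Now take $d\ge4$, $q=2$ and $k=0$, so that $B\Gamma=\mathbb{RP}^\infty\times\mathbb T^d$. Let $X$ be given by Propositions 3 and 4 with $z=0$.

For $j\le d$, the torsion subgroup of $H^j(Y;\mathbb Z)$ is isomorphic to that of $H_{j-1}(Y)$. By Lemma 1 this homology group is $H_{j-1}(B\Gamma)$, whose torsion is killed by $2$. By Lemma 7 and Poincaré duality for $\mathbb Z^d$,
$$H_{d-j}(\mathbb Z^d;C(X,\mathbb Z))\cong\check H^j(\Omega;\mathbb Z)=\varinjlim\big(H^j(Y;\mathbb Z),\sigma^*\big).$$
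So these groups have no element of order $4$.

Let $\alpha\in H^1(Y;\mathbb Z/2)$ be the pullback of the generator of $H^1(\mathbb{RP}^\infty;\mathbb Z/2)$. By Lemma 1, the map $H^j(B\Gamma;\mathbb Z/2)\to H^j(Y;\mathbb Z/2)$ is injective for $j\le d$. So $\alpha^4\ne0$. The endomorphism $\psi$ preserves the projection $\Gamma\to\mathbb Z/2$, so $\sigma^*\alpha=\alpha$. Hence $\alpha^4$ remains nonzero on $\Omega$.

Let $\eta$ be the complexification of the real line bundle on $\Omega$ with first Stiefel–Whitney class $\alpha$. Put $u=[\eta]-1\in K^0(\Omega)$. Since $\eta\otimes\eta$ is trivial, $u^2=-2u$. Since $u$ is nilpotent, its additive order is a power of $2$.

The class $c_2(\eta\oplus\eta)=c_1(\eta)^2$ reduces mod $2$ to $\alpha^4\ne0$, so $2u\ne0$. Thus some multiple of $u$ has order $4$. Finally, $K^0(\Omega)\cong K_d(\mathcal A)$ by the Connes–Thom isomorphism. ∎
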